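\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{proposition*}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Rc}{\check R}
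\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ptr}{ptr}

\begin{document}

\title[Theta webs and SU($n$) conformal blocks]{Theta Webs and Orthonormal Bases of\\ SU($n$) Conformal Blocks at Every Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pants decomposition of a closed surface of genus $g\ge2$ determines $(g-1)(n^2-1)$ webs in its SL($n$)-skein algebra, each with one sink and one source. We prove that, for every $n$ and every level $k$, these webs commute on the SU($n$) Witten--Reshetikhin--Turaev space, and that this space is the regular representation of the algebra they generate. In particular their joint eigenspaces are lines.

We then deform the webs into explicit commuting normal operators with simple joint spectrum. This resolves all fusion multiplicities, and extends the orthonormal basis of colored trivalent graphs from SU($2$) to SU($n$) at all levels. The proof identifies joint eigenvalues with equivariant rational curves in the Grassmannian $\Gr(n,n+k)$, and combines the smoothness of the space of these curves with the Azumaya property of the rational Cherednik algebra.
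\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Much of SL($2$) skein theory rests on explicit bases. For the Witten--Reshetikhin--Turaev (WRT) space of a closed surface, the standard basis consists of the admissible colorings of a trivalent graph \cite{BHMV}. It is orthogonal, and skein theory characterizes it: it is the joint eigenbasis of the curves of a pants decomposition.

L\^e and Sikora \cite{LS} developed the theory of the SL($n$)-skein algebras $\mathcal S_n(\Sigma)$, and pointed to the lack of bases as the main obstacle in higher rank. For WRT spaces the obstacle takes the following form. When $n\ge3$, the pants curves determine the colors of the edges of the graph, but each vertex still carries a fusion space
$$F=F^\nu_{\lambda\mu}=\Hom(V_\nu,V_\lambda\ot V_\mu),$$
whose dimension is unbounded as the level grows. One would like natural commuting operators which split $F$ into lines. For the Lie algebra $sl_n$ this is the classical missing label problem, see \cite{CPV}. We solve it for the fusion categories of SU($n$), at every level.

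\subsection{Theta webs}

Let $P$ be a pair of pants, viewed as a neighborhood of a planar theta graph. For $a+b+c=n$, let $\theta_{abc}\in\mathcal S_n(P)$ be the $n$-web with a source at one vertex and a sink at the other, and with $a$, $b$, $c$ parallel strands along the three edges. It quantizes the coefficient of $x^ay^bz^c$ in $\det(xA+yB+zC)$, where $A,B,C$ are the holonomies along the edges. If one index is zero, then $\theta_{abc}$ is a multiple of a boundary curve colored by an exterior power. There are $\binom{n-1}2$ other theta webs.

\begin{theorem*}[Thm.~\ref{t.main}]
Let $n\ge2$ and $k\ge1$, and let $F\neq0$ be a fusion space of SU($n$) at level $k$. The theta webs generate a commutative subalgebra $\cT\subset\End(F)$, and $F$ is a free $\cT$-module of rank one. Every joint eigenspace of the theta webs is one-dimensional.
\end{theorem*}

Thus $\cT$ is a maximal commutative subalgebra, and its dimension is the fusion coefficient.

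\subsection{Closed surfaces}

Let $\Sigma$ be a closed surface of genus $g\ge2$ with a pants decomposition, and let $\cV_k(\Sigma)$ be its SU($n$) WRT space of level $k$. The colored pants curves and the other theta webs give
$$(3g-3)(n-1)+(2g-2)\tbinom{n-1}2=(g-1)(n^2-1)$$
elements of $\mathcal S_n(\Sigma)$. This number is half the dimension of the SL($n$)-character variety.

\begin{corollary*}[Cor.~\ref{c.closed}]
For every $k$, these elements commute on $\cV_k(\Sigma)$, their joint eigenspaces are lines, and $\cV_k(\Sigma)$ is the regular representation of the algebra they generate.
\end{corollary*}

\subsection{Orthonormal bases}

At roots of unity the theta webs need not be diagonalizable (Remark~\ref{r.jordan}). In Section~\ref{s.normal} we deform them into explicit operators $D_1(x),\dots,D_n(x)$ on $F$. These are polynomials in $x$, they depend on two phases $\alpha,\beta$, and they are given by the same diagrams at all levels.

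\begin{theorem*}[Thm.~\ref{t.normal}]
Let $|\alpha|=|\beta|=1$, with $\beta$ not a root of unity and $\alpha$ transcendental over $\mathbb Q(\beta)$. For all $n$ and $k$, the coefficients of the $D_j(x)$ are commuting normal operators with simple joint spectrum on every fusion space. Their eigenvectors yield an orthonormal basis of $\cV_k(\Sigma)$, determined up to order and unit scalars.
\end{theorem*}

For example, $\alpha=e^{i}$ and $\beta=(3+4i)/5$ work for all ranks, levels and colors at once.

\subsection{Eigenvalues as rational curves}

Put $r=n+k$. The group $\Z/r$ acts on $\PP^1$ by rotation, and on $\Gr(n,r)$ by a cyclic shift of coordinates.

\begin{proposition*}[Cor.~\ref{c.curves}]
$\Spec\cT$ is a subscheme of the variety of $\Z/r$-equivariant maps $\gamma:\PP^1\to\Gr(n,r)$ of degree $|\mu|$. The points $\gamma(0)$ and $\gamma(\infty)$ are the fixed points corresponding to $\nu$ and $\lambda$.
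\end{proposition*}

The proof of the main theorem has two halves. We split $V_\mu$ into $m=|\mu|$ strands carrying spectral parameters, and use the smoothness of this variety of curves to show that a certain module has fibers of dimension $m!$. We then make each fiber a module over the rational Cherednik algebra. Its dimension forces it to be simple, and a multiplicity one property of simple modules finishes the proof.

\subsection{Relation to earlier work}

The operators used here are transfer matrices. For $q=1$, Mukhin, Tarasov and Varchenko \cite{MTV} proved that the Gaudin algebra acts on each $gl_n$ multiplicity space as the algebra of functions on an intersection of Schubert cells, and deduced simple spectrum for real parameters. See \cite{Ry,HKRW} for other Lie algebras. The idea of exploiting a smooth source of a Wronski map comes from their work. For trigonometric chains, completeness results with generic parameters are in \cite{RTV,MN}, and closed and open chains in arbitrary representations are treated in \cite{ACDFR}. We know of no earlier completeness theorem for SU($n$) fusion spaces with $n\geq 3$. There $q$ is a root of unity, and both the twist and the inhomogeneities are resonant.

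Several ingredients are known, and we include proofs in the form we need. Lemma~\ref{l.fusion} is a form of Cherednik's fusion procedure, cf.\ \cite{IMO}. Proposition~\ref{p.wronski} is the quantum MacMahon identity, cf.\ \cite{CFRS}, and its truncation at roots of unity goes back to Bazhanov and Reshetikhin \cite{BR}. The passage from periodic recurrences to Grassmannians is as in \cite{MOST}. Lemma~\ref{l.multone} is essentially due to Bellamy \cite{Be}, and Subsection~\ref{ss.action} follows Lusztig's reduction to graded Hecke algebras \cite{Lu}. The $D_j(x)$ are double row transfer matrices in the sense of Sklyanin \cite{Sk}. The polynomial $\det(xA+yB+zC)$ was used by Speyer \cite{Sp} to study Horn's problem.

\subsection{Limits of the results}

The orthonormal basis depends on $\alpha$ and $\beta$. For a given $F$ and $\beta$ only finitely many $\alpha$ can fail, but we do not determine them. We also do not give equations for $\Spec\cT$. In view of \cite{Wi}, it is natural to expect a quantum Schubert intersection.

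\section{Fusion categories and theta webs}

\subsection{Notations and conventions}\label{ss.notation}

Fix $n\ge2$ and $k\ge1$, and put
$$r=n+k,\qquad q=e^{\pi i/r},\qquad \zeta=q^2,\qquad \delta=q-q^{-1},\qquad [j]=(q^j-q^{-j})/\delta .$$
Let $\cC$ be the unitary modular category of SU($n$) at level $k$ \cite{We,Bl}. Call $\lambda\in\Z^n$ {\bf admissible} if it is weakly decreasing and $\lambda_1-\lambda_n\le k$. The simple objects are the $V_\lambda$ with $\lambda$ admissible, taken modulo $(1,\dots,1)$. We write $V=V_{(1,0,\dots,0)}$.

Webs act through the Reshetikhin--Turaev functor \cite{Tu}. Rescaling a web does not affect any of our statements, so the sign conventions of \cite[\S3.3, \S11.2]{LS} play no role.

We use the $gl_n$ normalization. Give $V_\lambda$ the degree $|\lambda|=\sum\lambda_i$, and multiply the braiding of objects of degrees $d,e$ by $q^{de/n}$. This multiplies the value of a ribbon graph by a phase which is an isotopy invariant. Let $c_+,c_-:X\ot Y\to Y\ot X$ be the crossings in which $X$ passes over and under $Y$, respectively. The following facts are standard.

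\begin{itemize}
\item[(F1)] $R=c_+\in\End(V\ot V)$ is unitary and $R-R^{-1}=\delta$. For $j<r$, the Hecke algebra $H_j$ contains the symmetrizer $S_j$ and the antisymmetrizer $A_j$, on which each $R_i$ acts by $q$ and $-q^{-1}$, respectively. In $\cC$ we have $S_j=0$ for $j>k$ and $A_j=0$ for $j>n$. The image of $A_j$ is denoted by $\Lambda^j$.
\item[(F2)] $V_\lambda\ot V$ is the sum of the $V_{\lambda+\epsilon_i}$ with $\lambda+\epsilon_i$ admissible. The monodromy $c_+c_+$ acts on these summands by the distinct scalars $\zeta^{\lambda_i+1-i}$.
\item[(F3)] A $0$-framed circle colored by $\Lambda^j$ and linking $V_\nu$ positively acts by the $j$-th elementary symmetric function of the numbers $q^{2\nu_i+n+1-2i}$.
\end{itemize}

Let $J_1=1$ and $J_{i+1}=R_iJ_iR_i$ be the Jucys--Murphy elements acting on $V^{\ot m}$. Let $\mu$ be a partition of $m$ with at most $n$ rows and with $\mu_1\le k$; every simple object has such a label. For a standard tableau $T$ of shape $\mu$, let $c_i=c_i(T)$ be the content (column minus row) of the box $i$. All contents lie in $[1-n,k-1]$, so
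\begin{equation}\label{e.contents}
|c_i-c_j|\le r-2 .
\end{equation}
Let $p_T$ be the orthogonal projection onto the joint eigenspace $\{J_i=\zeta^{c_i}\}$. By (F2) its image is isomorphic to $V_\mu$.

\subsection{Crossings with a spectral parameter}

Put $L(u)=c_+-uc_-$. On $V\ot V$ we write it as $\Rc(u)=R-uR^{-1}$. Then
\begin{equation}\label{e.unitarity}
\Rc(1)=\delta,\qquad \Rc(u)\Rc(u^{-1})=(q-q^{-1}u)(q-q^{-1}u^{-1}),
\end{equation}
and $\Rc(\zeta)$ is a nonzero multiple of $A_2$. When strands carry parameters, a crossing stands for $L(x/y)$, where $x$ and $y$ are the parameters of the left and the right incoming strand.

\begin{lemma}\label{l.YB}
For any object $U$, these crossings satisfy the Yang--Baxter equation on $U\ot V\ot V$ and on $V\ot V\ot U$.
\end{lemma}

\begin{proof}
By symmetry it suffices to show that on $U\ot V\ot V$
$$\Rc(z_1/z_2)\,L(x/z_2)L(x/z_1)=L(x/z_1)L(x/z_2)\,\Rc(z_1/z_2).$$
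The terms of degree $0$ and $2$ in $x$ agree by naturality. Let $G$ be the braid in which $U$ passes under the first $V$ and over the second, and let $G'$ be the opposite one. With $v=z_1/z_2$, the linear term reads
$$(R-vR^{-1})(G+vG')=(vG+G')(R-vR^{-1}).$$
This follows from $RG=G'R$ and $R-R^{-1}=\delta$.
\end{proof}

\begin{lemma}\label{l.fusion}
Let $z_i=\zeta^{c_i(T)}$. As maps $V\ot V^{\ot m}\to V^{\ot m}\ot V$,
$$p_T\,\Rc_m(x/z_m)\cdots\Rc_1(x/z_1)=\prod_{i=2}^m(1-x/z_i)\cdot p_T\,L(x),$$
where $L(x)$ is the crossing of $V$ with $V^{\ot m}$. The mirror statement, with left and right exchanged, holds as well.
\end{lemma}

\begin{proof}
Let $C_\pm=R_{m-1}^{\pm1}\cdots R_1^{\pm1}$. Then
$$\Rc_m(x/z_m)(C_+-xC_-)=(1-x/z_m)(R_mC_+-xR_m^{-1}C_-)+x\delta\,(z_m^{-1}C_+-C_-).$$
Since $C_+=J_mC_-$, the last term is killed by $p_T$. Induct on $m$.
\end{proof}

\subsection{Theta webs}\label{ss.theta}

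View $P$ as a horizontal disk with two holes, through which pass vertical strands colored by $V_\lambda$ and $V_\mu$. Webs in $P$ then act on $F=\Hom(V_\nu,V_\lambda\ot V_\mu)$. We choose the label $\nu$ so that $|\nu|=|\lambda|+|\mu|$.

For $0\le i\le j\le n$, let $\Theta^j_i$ consist of $j$ parallel strands going around $V_\lambda$, with $A_j$ inserted, of which $i$ pass between $V_\lambda$ and $V_\mu$ and the other $j-i$ also go around $V_\mu$. Up to a nonzero scalar, $A_j$ is a sink and a source joined by $n-j$ strands. Hence $\Theta^j_i$ is a nonzero multiple of $\theta_{n-j,\,i,\,j-i}$.

The half twist exchanging the two holes also exchanges the two vertices of the theta graph. So the theta webs with reversed orientation on $F^\nu_{\lambda\mu}$ are conjugate, by the braiding, to the theta webs on $F^\nu_{\mu\lambda}$. By unitarity, the reversed webs are the adjoints of the theta webs, up to scalars.

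\section{Transfer operators on a cylinder}

\subsection{Definition and commutativity}

Fix $\lambda,\nu$ and $m=|\nu|-|\lambda|\ge2$, and suppose that
$$W=\Hom(V_\nu,V_\lambda\ot V^{\ot m})$$
is nonzero. Take the $V_\lambda$-strand to be the axis of a vertical cylinder. Draw $m$ upward $V$-strands, the {\bf sites}, on the front of the cylinder, with parameters $z_1,\dots,z_m$. Diagrams on the cylinder with these endpoints act on $W$. Let $\Omega$ be the operator which moves the last site around the back to the first position.

For $0\le j\le n$, let $t_j(x)=t_j(x;z)$ be given by a horizontal circle with color $\Lambda^j$ and parameter $x$, running from left to right along the front. It crosses site $i$ by $L(x/z_i)$, so $t_j$ is a polynomial of degree at most $m$ in $x$. By (F2), $c_+=\zeta c_-$ on $\Lambda^n\ot V$. Together with (F3) this gives
\begin{equation}\label{e.ends}
t_0(x)=w(x):=\prod_{i=1}^m(1-x/z_i),\qquad t_n(x)=\zeta^{|\nu|}w(\zeta^{-1}x).
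\end{equation}
Let $s_i$ exchange $z_i$ and $z_{i+1}$. By Lemma~\ref{l.YB} and isotopy, every coefficient $t(z)$ of $t_j(x;z)$ satisfies
\begin{gather}
\Rc_i(z_i/z_{i+1})\,t(z)=t(s_iz)\,\Rc_i(z_i/z_{i+1}),\label{e.exchange}\\
t(z_1,\dots,z_m)\,\Omega=\Omega\,t(z_2,\dots,z_m,z_1).\label{e.rotate}
\end{gather}

\begin{proposition}\label{p.commute}
The coefficients of all $t_j(x;z)$ commute. For generic $z$ they have simple joint spectrum on $W$.
\end{proposition}

\begin{proof}
By \eqref{e.exchange} and \eqref{e.rotate}, each coefficient commutes with
$$K_i=\Rc_{i-1}(z_i/z_{i-1})\cdots\Rc_1(z_i/z_1)\,\Omega\,\Rc_{m-1}(z_i/z_m)\cdots\Rc_i(z_i/z_{i+1}).$$
Let $z_1\gg\dots\gg z_m$. After rescaling, $K_i$ tends to $\hat J_i=R_{i-1}\cdots R_1\Omega R_{m-1}^{-1}\cdots R_i^{-1}$. Up to a common scalar, $\hat J_i$ is the monodromy of site $i$ with $V_\lambda\ot V^{\ot(i-1)}$. By (F2), the $\hat J_i$ have simple joint spectrum on $W$.

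So for generic $z$ some linear combination of the $K_i$ has distinct eigenvalues, and every coefficient is a polynomial in it. Finally, $t_1(z_i)=\delta K_i$, because $\Rc(1)=\delta$.
\end{proof}

Let $\cO=\C[z_1^{\pm1},\dots,z_m^{\pm1}]^{\fS_m}$ and $\cP=W\ot\C[z_1^{\pm1},\dots,z_m^{\pm1}]$. Let $\cB\subset\End_\cO(\cP)$ be the $\cO$-algebra generated by the coefficients of the $t_j(x)$. It is commutative, finite and torsion-free over $\cO$. Its elements are diagonalizable for generic $z$, so it is reduced.

The fiber of $\cP$ over a generic point of $\Spec\cO$ is the sum of $m!$ copies of $W$, one for each ordering of $z$. By \eqref{e.exchange} these copies are isomorphic $\cB$-modules. Hence
\begin{equation}\label{e.rank}
\cP\text{ has rank }m!\text{ on every irreducible component of }\Spec\cB .
\end{equation}

\subsection{Several horizontal strands}

Let $j<r$. Draw $j$ horizontal $V$-strands with parameters $x_s=\zeta^{1-s}x$, numbered from the top. Let $M$ denote their passage through all the sites. For $g\in H_j$, let $\varphi(g)$ be the operator obtained by closing up $gM$ around the back of the cylinder. Put
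$$e_j(x)=\varphi(A_j),\qquad h_j(x)=\varphi(S_j),\qquad e_0=h_0=1 .$$
The projection $A_j$ equals $p_T$ for a one-column tableau. The mirror form of Lemma~\ref{l.fusion}, applied at each site, gives
\begin{equation}\label{e.et}
e_j(x)=w(x_1)\cdots w(x_{j-1})\,t_j(x_j)\qquad(1\le j\le n).
\end{equation}

\begin{proposition}\label{p.theta}
Let $T$ be a standard tableau of shape $\mu$, and let $z_i=\zeta^{c_i(T)}$. Then $p_Tt_j(x)=p_Tt_j(x)p_T$. On $p_TW\cong F$, the coefficients of $p_Tt_j(x)p_T$ span the same space as $\Theta^j_0,\dots,\Theta^j_j$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l.fusion} to each horizontal strand of $e_j(x)$. Up to a nonzero scalar polynomial, $p_Te_j(x)$ equals
$$\sum_{I\subset\{1,\dots,j\}}\ \prod_{s\in I}(-x_s)\cdot\Theta_I\,p_T,$$
where in $\Theta_I$ the strands in $I$ pass inside all the sites and the others pass outside.

Exchanging a strand in $I$ with an adjacent strand not in $I$ conjugates the passage by some $R_s$, as in the identity $RG=G'R$ above. This has no effect after closing up with $A_j$. Hence $\Theta_I=\Theta^j_{|I|}$. The coefficient of $\Theta^j_i$ is therefore $(-x)^i$ times a power of $q$ times $[j]!/([i]![j-i]!)$, which is nonzero because $j<r$. Now use \eqref{e.et}.
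\end{proof}

In particular, the theta webs commute on $F$, and $\cT$ is a quotient of $\cB$.

\subsection{The functional relation}

\begin{proposition}\label{p.wronski}
For $1\le j<r$ we have $\sum_{a+b=j}(-1)^ae_a(x)\,h_b(\zeta^{-a}x)=0$. Moreover $e_a=0$ for $n<a<r$, and $h_b=0$ for $k<b<r$.
\end{proposition}

\begin{proof}
The vanishing statements are (F1). Write $A_{[a,a']}$ and $S_{[a,a']}$ for the projections on the strands $a,\dots,a'$.

Since $x_s/x_{s+1}=\zeta$, Lemma~\ref{l.YB} gives $A_{[s,s+1]}M=M'A_{[s,s+1]}$ for some $M'$. Sliding $S_{[s,s+1]}$ around the back, we get $\varphi(S_{[s,s+1]}\,g\,A_{[s,s+1]})=0$ for all $g$. Let $A$ and $S$ be the two projections on any interval of strands. Then $1-A$ lies in the right ideal generated by the $S_{[s,s+1]}$ in that interval, and $1-S$ lies in the left ideal generated by the $A_{[s,s+1]}$. Consequently
\begin{equation}\label{e.manin}
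\varphi(AgA)=\varphi(gA),\qquad \varphi(SgS)=\varphi(Sg).
\end{equation}

Let $a+b=j$ and $E=A_{[1,a]}S_{[a+1,j]}$. The recursions for the projections give
\begin{align*}
[b+1]\,A_{[1,a]}S_{[a,j]}A_{[1,a]}&=E\,(q^{-b}+[b]R_a)\,E,\\
[a+1]\,S_{[a+1,j]}A_{[1,a+1]}S_{[a+1,j]}&=E\,(q^{a}-[a]R_a)\,E .
\end{align*}
The first line times $[a]$, plus the second times $[b]$, equals $[j]E$. Here a line is omitted when its multiplier is zero. Put
$$\psi_a=[a][j-a+1]\,\varphi(S_{[a,j]}A_{[1,a]}),\qquad \psi_0=\psi_{j+1}=0 .$$
By \eqref{e.manin}, $[j]\varphi(E)=\psi_a+\psi_{a+1}$. Since $\varphi(E)=e_a(x)h_b(\zeta^{-a}x)$ and $[j]\ne0$, the alternating sum telescopes to zero.
\end{proof}

By induction, the coefficients of the $h_b(x)$ lie in $\cB$.

\section{Rational curves in the Grassmannian}

\subsection{A periodic recurrence}

Call a point of $\Spec\cB$ {\bf general} if it lies over a $z$ for which $z_1^r,\dots,z_m^r$ are distinct and the $K_i$ are invertible. General points are dense, so identities in $\cB$ can be checked at them. At a general point the $t_j(x)$ are scalar polynomials, and $t_1\neq0$. For generic $x$, consider the recurrence
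\begin{equation}\label{e.rec}
\sum_{j=0}^n(-1)^j\,t_j(\zeta^sx)\,f_{s+j}=0\qquad(s\in\Z).
\end{equation}
Its solutions form an $n$-dimensional space $\gamma(x)$. Let $\EE\cong\C^r$ be the space of sequences with $f_{s+r}=(-1)^{n-1}f_s$, and let $(\tau f)_s=f_{s+1}$.

\begin{lemma}\label{l.periodic}
At a general point, $\gamma(x)\subset\EE$ and $\gamma(\zeta x)=\tau\gamma(x)$.
\end{lemma}

\begin{proof}
The second claim is clear. Put
$$\bar e_a(x)=\frac{t_a(\zeta^{1-a}x)}{w(\zeta^{1-a}x)},\qquad \bar h_b(x)=\frac{h_b(x)}{w(x)w(\zeta^{-1}x)\cdots w(\zeta^{1-b}x)} .$$
By \eqref{e.et}, the identity of Proposition~\ref{p.wronski} holds for $\bar e$ and $\bar h$. Equation number $s$ of \eqref{e.rec} can be written as $\sum_a(-1)^a\bar e_a(\zeta^{s+a-1}x)f_{s+a}=0$. Multiply equation number $s+b$ by $\bar h_b(\zeta^{s+b-1}x)$, and sum over $0\le b\le k$. The coefficients of $f_{s+1},\dots,f_{s+r-1}$ cancel. Thus $f_s$ is a multiple of $f_{s+r}$, with a factor which does not depend on the solution $f$.

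The map $\tau^r$ preserves $\gamma(x)$, and we have shown that each functional $f\mapsto f_s$ is an eigenvector of its transpose. Up to scale, \eqref{e.rec} is the only linear relation among $f_s,\dots,f_{s+n}$. It involves both $f_s$ and $f_{s+1}$, so these two have the same eigenvalue. Hence $\tau^r$ acts on $\gamma(x)$ by a scalar $c(x)$.

By \eqref{e.ends}, $c(x)^n=\prod_{s=0}^{r-1}t_0(\zeta^sx)/t_n(\zeta^sx)=1$. So the rational function $c$ is constant. At $x=0$ the recurrence has constant coefficients, and by (F3) its characteristic roots are $q^{-(2\nu_i+n+1-2i)}$. Their $r$-th powers equal $(-1)^{n-1}$.
\end{proof}

Define vectors $v_s(x)$ by taking $v_1,\dots,v_n$ to be the standard basis of $\C^n$ and imposing \eqref{e.rec}. For an $n$-element subset $I\subset\Z$ put
$$P_I(x)=w(x)\det\big(v_s(x)\big)_{s\in I} .$$
For $I\subset\{1,\dots,r\}$ these are Pl\"ucker coordinates of $\gamma(x)$. By \eqref{e.ends} and Cramer's rule,
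\begin{equation}\label{e.plucker}
P_{\{s+1,\dots,s+n\}}(x)=\zeta^{-s|\nu|}w(\zeta^sx),\qquad t_j(\zeta x)=\zeta^{|\nu|}P_{\{1,\dots,n+1\}\setminus\{j+1\}}(x).
\end{equation}

\begin{lemma}\label{l.poly}
Each $P_I(x)$ lies in $\cB[x]$ and has degree at most $m$.
\end{lemma}

\begin{proof}
First work at a general point, and let $x_0\in\C$. The orbit $\{\zeta^sx_0\}$ contains at most one root of $w$. Choose $s$ such that $w(\zeta^sx_0),\dots,w(\zeta^{s+k-1}x_0)$ are nonzero. The equations numbered $s+1,\dots,s+k$ express $v_{s+n+1},\dots,v_{s+r}$ through $v_{s+1},\dots,v_{s+n}$, with coefficients regular at $x_0$. By Lemma~\ref{l.periodic}, $P_I$ is then $P_{\{s+1,\dots,s+n\}}$ times a function regular at $x_0$. So $P_I$ is a polynomial. The ratios $t_j/t_n$ are bounded at infinity, so its degree is at most $m$.

By definition, $P_I$ is an element of $\cB[x]$ divided by a product of polynomials $w(\zeta^sx)$. Their leading coefficients are units, so we can divide with remainder in $\cB[x]$. The remainder, and the coefficients of the quotient above degree $m$, vanish at general points. Hence they are zero.
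\end{proof}

\subsection{Smoothness}

Let $\cX$ be the scheme of maps $\gamma:\PP^1\to\Gr(n,\EE)$ of degree $m$ such that $\gamma(\zeta x)=\tau\gamma(x)$.

\begin{lemma}\label{l.smooth}
$\cX$ is smooth of pure dimension $m$.
\end{lemma}

\begin{proof}
The tangent bundle $\mathsf T$ of the Grassmannian is globally generated, so the scheme of all maps of degree $m$ is smooth. The scheme $\cX$ is the fixed locus of $\Z/r$ in it. Hence $\cX$ is smooth, with tangent spaces $H^0(\gamma^*\mathsf T)^{\Z/r}$.

The bundle $\gamma^*\mathsf T$ has rank $nk$ and degree $rm$. It splits equivariantly into line bundles of degrees $d_i\ge0$. Such a line bundle has $(d_i-a_i-b_i)/r+1$ independent invariant sections, where $a_i,b_i\in\{0,\dots,r-1\}$ represent, up to fixed signs, its weights at $0$ and at $\infty$.

The eigenvalues of $\tau$ on $\EE$ form a coset of $\langle\zeta\rangle$. So the weights of $\mathsf T$ at a fixed point are the differences $j-i$ with $i\in I$ and $j\notin I$, for some $n$-element subset $I\subset\Z/r$. Their representatives in $\{0,\dots,r-1\}$ sum to
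$$n\binom r2-r\binom n2=\frac{rnk}2,$$
and the same holds for their negatives. The tangent space therefore has dimension $(rm-rnk)/r+nk=m$.
\end{proof}

\begin{theorem}\label{t.free}
Let $U\subset\Spec\cB$ be the open set where $\{z_1,\dots,z_m\}$ contains no coset of $\langle\zeta\rangle$. The $P_I$ define an open immersion $U\to\cX$. For every maximal ideal $\fm\in U$,
$$\dim\cP/\fm\cP=m! .$$
\end{theorem}

\begin{proof}
On $U$ the polynomials $w(\zeta^sx)$ have degree exactly $m$ and no common root. By \eqref{e.plucker} and Lemma~\ref{l.poly}, the $P_I$ define a family of maps $\PP^1\to\Gr(n,\EE)$ of degree $m$. The family is equivariant at general points, hence everywhere, because $U$ is reduced.

By \eqref{e.plucker}, the coefficients of the $P_I$, together with the inverse of the leading coefficient of $w$, generate $\cB$. They are pulled back from regular functions on an open subset of $\cX$, namely from the coefficients of the Pl\"ucker coordinates normalized by $P_{\{1,\dots,n\}}(0)=1$. So $U\to\cX$ is an immersion. Since $U$ has pure dimension $m$, Lemma~\ref{l.smooth} shows that it is an open immersion. In particular $\cB_\fm$ is regular of dimension $m$.

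The module $\cP$ is free over $\cO$, so $\cP_\fm$ has depth $m$. By the Auslander--Buchsbaum formula it is free over $\cB_\fm$. Its rank is $m!$ by \eqref{e.rank}.
\end{proof}

\begin{corollary}\label{c.curves}
For $F=F^\nu_{\lambda\mu}$, the scheme $\Spec\cT$ is a subscheme of $\cX$. For each of its points, $\gamma(0)$ and $\gamma(\infty)$ are spanned by the eigenvectors of $\tau$ with eigenvalues $q^{-(2\nu_i+n+1-2i)}$ and $q^{-(2\lambda_i+n+1-2i)}$, respectively.
\end{corollary}

\begin{proof}
By \eqref{e.contents}, the contents of $\mu$ miss a residue modulo $r$, so $\Spec\cT\subset U$. At $x=0$ and $x=\infty$ the ratio $t_j/t_0$ is a circle around $V_\nu$ and around $V_\lambda$, respectively. Apply (F3).
\end{proof}

\section{Cherednik algebras and the main theorem}

\subsection{A multiplicity one lemma}

The rational Cherednik algebra $\mathsf H$ at level zero is generated by $\fS_m$, by commuting elements $X_i$ and by commuting elements $Y_i$. The group $\fS_m$ permutes the $X_i$ and the $Y_i$, and
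$$[Y_i,X_j]=-s_{ij}\quad(i\ne j),\qquad [Y_i,X_i]=\sum_{j\ne i}s_{ij}.$$
We use the following theorem of Etingof and Ginzburg \cite{EG}: $\mathsf H$ is finite over its center $Z$, and $\mathsf H/\fn\mathsf H\cong\mathrm{Mat}_{m!}(\C)$ for every maximal ideal $\fn\subset Z$.

The trigonometric algebra $\mathsf H'$ is generated by $\fS_m=\langle\sigma_1,\dots,\sigma_{m-1}\rangle$, by commuting elements $u_1,\dots,u_m$, and by an invertible element $\omega$. The relations are
\begin{gather*}
u_{i+1}=\sigma_iu_i\sigma_i+\sigma_i,\qquad \sigma_iu_j=u_j\sigma_i\quad(j\ne i,i+1),\\
\omega u_i\omega^{-1}=u_{i+1}\quad(i\in\Z/m),\qquad \omega\sigma_i\omega^{-1}=\sigma_{i+1}\quad(i\le m-2),\qquad \omega^2\sigma_{m-1}\omega^{-2}=\sigma_1 .
\end{gather*}
It is the localization of $\mathsf H$ at the $X_i$, with $X_1=\omega\sigma_{m-1}\cdots\sigma_1$ and $Y_1=X_1^{-1}u_1$, see \cite{Su}. It has an anti-involution which fixes the $\sigma_i$ and $u_i$ and inverts $\omega$.

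\begin{lemma}\label{l.multone}
Let $E$ be an $\mathsf H'$-module of dimension $m!$. Let $Q$ be a quotient of $E$, as a module over the $\sigma_i$ and $u_i$, on which $u_1$ acts by zero. Then $Q$ is a multiplicity free representation of $\fS_m$.
\end{lemma}

\begin{proof}
Through the anti-involution, $E^*$ is an $\mathsf H$-module. It has dimension $m!$, so it is simple. Its subspace $Q^*$ is stable under $\fS_m$ and killed by $Y_1$, hence by all $Y_i$. For an irreducible representation $N$ of $\fS_m$, let $\Delta=\C[X]\ot N$ be the Verma module, induced from $N$ with the $Y_i$ acting by zero. It suffices to show that $\dim\Hom_{\mathsf H}(\Delta,E^*)\le1$.

Grade $\mathsf H$ by $\deg X_i=1$ and $\deg Y_i=-1$. Every nonzero graded quotient of $\Delta$ is generated by its lowest component $N$. Its endomorphism algebra is therefore non-negatively graded, with degree zero part $\C$. In particular this applies to the image of $Z$ in $\End(\Delta)$. Let $\fn_0\subset Z$ be the maximal ideal corresponding to the positive part of that image.

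The endomorphism algebra of $\Delta/\fn_0\Delta$ is a matrix algebra, and its positive part is a nilpotent ideal. So it equals $\C$, and $\dim\Delta/\fn_0\Delta=m!$. By the graded Nakayama lemma, $\Delta$ is generated over $Z$ by $m!$ elements. Hence $\dim\Delta/\fn\Delta\le m!$ for every $\fn$, which gives the claim.
\end{proof}

\subsection{An action on the fibers}\label{ss.action}

Fix $\mu$ as in Subsection~\ref{ss.notation}, with $|\mu|=m$. Let $O\subset\Z^m$ be the set of all rearrangements of its contents, and substitute $z_i=e^{2\pi iu_i/r}$. Let $\widehat\cP$ be the direct sum, over $\chi\in O$, of the spaces of germs at $u=\chi$ of holomorphic $W$-valued functions.

By \eqref{e.contents}, different $\chi$ give different points $z$. So if $\fm\subset\cB$ is a maximal ideal lying over the unordered tuple $\{\zeta^{c_1},\dots,\zeta^{c_m}\}$, then $\widehat\cP/\fm\widehat\cP=\cP/\fm\cP$.

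On meromorphic germs define
$$(\tilde s_if)(z)=\frac{\Rc_i(z_{i+1}/z_i)}{q-q^{-1}z_{i+1}/z_i}\,f(s_iz),\qquad (\omega f)(z)=\Omega f(z_2,\dots,z_m,z_1),$$
and
\begin{equation}\label{e.sigma}
\sigma_i=\Big(1-\frac1{u_{i+1}-u_i}\Big)\tilde s_i+\frac1{u_{i+1}-u_i}.
\end{equation}

\begin{lemma}\label{l.action}
The operators $\sigma_i$, $u_i$ and $\omega$ make $\widehat\cP$ an $\mathsf H'$-module, and they commute with $\cB$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.YB} and \eqref{e.unitarity}, the $\tilde s_i$ define an action of $\fS_m$ which permutes the $u_i$. Formula \eqref{e.sigma} is the usual embedding of the degenerate affine Hecke algebra into $\C(u)\rtimes\fS_m$. The relations involving $\omega$ follow from $\Omega R_i\Omega^{-1}=R_{i+1}$ and $\Omega^2R_{m-1}\Omega^{-2}=R_1$. Commutation with $\cB$ is \eqref{e.exchange} and \eqref{e.rotate}.

It remains to check that $\sigma_if$ is holomorphic at $\chi$ for $f\in\widehat\cP$. Put $d=\chi_{i+1}-\chi_i$. If $d=0$, then $(1-\tilde s_i)f$ vanishes along $u_{i+1}=u_i$, because $\Rc(1)=\delta$. If $d=1$, then the simple pole of $\tilde s_i$ along $u_{i+1}-u_i=1$ is cancelled by its coefficient in \eqref{e.sigma}. For any other $d$ we have $\zeta^d\neq\zeta$ by \eqref{e.contents}, and there is no pole.
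\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{t.main}
Let $F=F^\nu_{\lambda\mu}\ne0$. The theta webs generate a commutative algebra $\cT\subset\End(F)$, and $F\cong\cT$ as a $\cT$-module. All joint eigenspaces are one-dimensional. The same holds for the theta webs with reversed orientation.
\end{theorem}

\begin{proof}
If $m=|\mu|\le1$ then $\dim F=1$, so let $m\ge2$. Commutativity follows from Propositions~\ref{p.commute} and~\ref{p.theta}. Consider the surjection
$$\varepsilon:\widehat\cP\to Q:=\bigoplus_Tp_TW,\qquad \varepsilon(f)_T=p_T\,f\big|_{u=c(T)},$$
where $T$ runs over the standard tableaux of shape $\mu$. Its kernel is stable under the $u_i$. It is stable under $\cB$ by Proposition~\ref{p.theta}.

We claim that the kernel is stable under $\sigma_i$. Let $d=c_{i+1}(T)-c_i(T)\ne0$. Let $T'$ be $T$ with $i$ and $i+1$ exchanged, and put $p_{T'}=0$ if $T'$ is not standard. We have $p_TR_i=p_TR_i(p_T+p_{T'})$. The relation $R_iJ_i=J_{i+1}(R_i-\delta)$ gives
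$$p_TR_ip_T=\frac{\delta\zeta^d}{\zeta^d-1}\,p_T .$$
Since $\Rc(u)=(1-u)R+u\delta$, it follows that $p_T\Rc_i(\zeta^d)=p_T\Rc_i(\zeta^d)p_{T'}$. By \eqref{e.sigma},
$$\varepsilon(\sigma_if)_T=d^{-1}\varepsilon(f)_T+\kappa\,p_T\Rc_i(\zeta^d)\,\varepsilon(f)_{T'}$$
for a constant $\kappa$. This proves the claim.

Thus $Q$ is a module over the $\sigma_i$, the $u_i$ and $\cB$, and $u_i$ acts on $p_TW$ by $c_i(T)$. In particular $u_1=0$, so the $u_i$ act as the Jucys--Murphy elements of $\C[\fS_m]$. Their spectrum shows that $Q$ is a multiple of the Specht module of shape $\mu$.

Let $\fm\subset\cB$ be the preimage of a maximal ideal of $\cT$. Then $Q/\fm Q$ is also a multiple of this Specht module. The multiplicity is the dimension of its $T$-weight space, which is $\dim F/\fm F$.

On the other hand, $Q/\fm Q$ is a quotient of $E=\cP/\fm\cP$. This is an $\mathsf H'$-module by Lemma~\ref{l.action}. By \eqref{e.contents} we have $\fm\in U$, so $\dim E=m!$ by Theorem~\ref{t.free}. Lemma~\ref{l.multone} now gives $\dim F/\fm F\le1$. By Nakayama's lemma $F$ is a cyclic $\cT$-module. It is faithful, so $F\cong\cT$.

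Applying this to $F^\nu_{\mu\lambda}$, we see from Subsection~\ref{ss.theta} that $F$ is also cyclic for the reversed webs. Each of the two families is adjoint to the other. A joint eigenspace of one family is dual to a space of coinvariants of the other, so it is one-dimensional.
\end{proof}

\begin{corollary}\label{c.closed}
Let $\Sigma$ be a closed surface of genus $g\ge2$ with a pants decomposition. The theta webs of all the pants commute on $\cV_k(\Sigma)$. This space is the regular representation of the algebra they generate, and their joint eigenspaces are lines.
\end{corollary}

\begin{proof}
The space $\cV_k(\Sigma)$ is the orthogonal sum, over the colorings of the pants curves, of the tensor products of the fusion spaces of the pants \cite{Tu}. The webs in one pair of pants act on the corresponding factor. The pants curves colored by exterior powers separate the summands, because these objects generate the fusion ring and the $S$-matrix is invertible. Apply Theorem~\ref{t.main} to each factor.
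\end{proof}

\begin{remark}\label{r.jordan}
Let $n=k=3$, and let all three colors be the adjoint representation. Then $\dim F=2$. The adjoint object is fixed by the invertible object of order three. A strand colored by the latter and joining $V_\lambda$ to $V_\mu$ gives an invertible operator on $F$. This strand crosses $\theta_{111}$ once, so it conjugates $\theta_{111}$ into its multiple by a primitive cube root of unity. Hence $\theta_{111}$ is nilpotent. By Theorem~\ref{t.main} it is a Jordan block.
\end{remark}

\section{Normal operators and orthonormal bases}\label{s.normal}

\subsection{Double row operators}

We now split both incoming colors into sites. Let $\mu$ and $\lambda$ be partitions as in Subsection~\ref{ss.notation}, with $l=|\mu|\ge1$ and $|\lambda|\geq1$; otherwise $\dim F\le1$. Put
$$m=|\mu|+|\lambda|,\qquad W=\Hom(V_\nu,V^{\ot m}).$$
Let $L_i$ and $L'_i$ denote the crossing $L$ when a $\Lambda^j$-strand passes site $i$ to the right and to the left, respectively. Define
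$$D_j(x;z)=\ptr_{\Lambda^j}\big(L_m(x/z_m)\cdots L_1(x/z_1)\,L_1'(xz_1)\cdots L_m'(xz_m)\big),$$
where $\ptr$ is the partial quantum trace over the last factor of $V^{\ot m}\ot\Lambda^j$.

Let $\cD$ be the algebra of all $\End(W)$-valued Laurent polynomials $D(z)$ which satisfy \eqref{e.exchange} and are invariant under $z_1\mapsto z_1^{-1}$ and under $z_m\mapsto z_m^{-1}$.

\begin{lemma}\label{l.D}
The algebra $\cD$ contains the coefficients of the $D_j(x;z)$. It is commutative, and it is stable under $D\mapsto D^\dagger$, where $D^\dagger(z)$ is the adjoint of $D(\bar z)$.
\end{lemma}

\begin{proof}
Relation \eqref{e.exchange} for $D_j$ follows from Lemma~\ref{l.YB}, the leftward strand having parameter $x^{-1}$. The product $L_1(u)L'_1(u')=c_+c_+-(u+u')+uu'c_-c_-$ is symmetric in $u,u'$, which gives invariance under $z_1\mapsto z_1^{-1}$. The expression $\ptr(L_m(u)\,Y\,L'_m(u'))$ is also symmetric in $u,u'$ when $Y$ does not involve site $m$. Indeed, in its two mixed terms this site lies entirely above or entirely below the closed strand, so both equal $\ptr(Y)\ot1$. This gives invariance under $z_m\mapsto z_m^{-1}$.

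Move site $i$ to the right end, invert its parameter, move it to the left end, invert its parameter again, and move it back. The resulting product $K_i'$ of operators $\Rc$ commutes with $\cD$. For $z_1\gg\dots\gg z_m\gg1$, the operator $K'_i$ tends, after rescaling, to $R_i^{-1}\cdots R_{m-1}^{-1}R_{m-1}^{-1}\cdots R_i^{-1}$. These limits have simple joint spectrum by (F2). So $\cD$ is commutative, as in Proposition~\ref{p.commute}.

Finally, the adjoint of $\Rc(\bar u)$ is $-u\Rc(u^{-1})$. Hence the adjoint of \eqref{e.exchange} is again of the form \eqref{e.exchange}.
\end{proof}

\subsection{Restriction to a fusion space}

Let $T$ and $T'$ be the standard tableaux of shapes $\mu$ and $\lambda$ filled row by row. Let $p$ be the product of $p_T$, acting on the first $l$ sites, and the mirror image of $p_{T'}$, acting on the remaining sites. It is an orthogonal projection, and $pW\cong F=\Hom(V_\nu,V_\mu\ot V_\lambda)$. For $\alpha,\beta\in\C^*$ define the point $z^\circ$ by
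$$z^\circ_i=\alpha\,\zeta^{c_i(T)}\quad(1\le i\le l),\qquad z^\circ_{m+1-i}=\big(\beta\,\zeta^{c_i(T')}\big)^{-1}\quad(1\le i\le m-l).$$
Put $\rho(D)=p\,D(z^\circ)\,p\in\End(F)$. The operators of the introduction are
$$D_j(x):=\rho\big(D_j(x;z)\big).$$

\begin{lemma}\label{l.rho}
Suppose that $\alpha^{2r}\ne1$ and $\beta^{2r}\ne1$. For $D\in\cD$,
$$p\,D(z^\circ)=p\,D(z^\circ)\,p=p\,D\big((z^\circ)^{-1}\big)\,p .$$
In particular $\rho$ is an algebra homomorphism.
\end{lemma}

\begin{proof}
Let $p_i$ be the projection attached to the first $i$ boxes of $T$. Let $z_s=z_s^\circ$ for $s\le i$, and let the other parameters be arbitrary. We show by induction on $i\le l$ that
\begin{equation}\label{e.ind}
p_iD(z)=p_iD(z)p_i=p_iD(z_1,\dots,z_i^{-1},\dots,z_m)p_i .
\end{equation}
For $i=1$ this is part of the definition of $\cD$.

For the inductive step, treat $z_i=y$ as a variable. Write $D[y]$ for the value of $D$, and put $\bar D[y]=p_{i-1}D[y]p_{i-1}$. Let
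$$\mathbf R(y)=\Rc_{i-1}(y/z_{i-1})\cdots\Rc_1(y/z_1),\qquad B(y)=\mathbf R(y^{-1})\,\mathbf R(y)^{-1}.$$
The operator $B(y)$ moves site $i$ to the left end and back. Hence $D[y^{-1}]B(y)=B(y)D[y]$.

By Lemma~\ref{l.fusion}, $p_{i-1}\mathbf R(y)$ is a nonzero scalar rational function times $p_{i-1}(J_i-y/\alpha)\,c_-$. Therefore $p_{i-1}B(y)$ is a nonzero scalar rational function times
$$b(y)=\big(J_i-(\alpha y)^{-1}\big)\big(J_i-y/\alpha\big)^{-1}p_{i-1}.$$
Using the inductive hypothesis, we obtain $\bar D[y^{-1}]\,b(y)=b(y)\,\bar D[y]$. The residue of $b(y)$ at $y=z_i^\circ$ is a multiple of $p_i$, and it is nonzero because $\alpha^{2r}\ne1$. So $\bar D[y^{-1}]p_i=p_i\bar D[y]$ at this point, which proves \eqref{e.ind}.

Applying \eqref{e.ind} for $i=l,l-1,\dots,1$ inverts the first $l$ parameters. The relations defining $\cD$ are preserved by $R_i\mapsto R_{m-i}$, $z_i\mapsto z_{m+1-i}^{-1}$. So the same argument applies to the remaining sites.
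\end{proof}

\subsection{Simple spectrum}

\begin{theorem}\label{t.normal}
Let $|\alpha|=|\beta|=1$, with $\alpha^{2r}\ne1$ and $\beta^{2r}\ne1$.
\begin{enumerate}
\item The coefficients of $D_1(x),\dots,D_n(x)$ are commuting normal operators on $F$.
\item For fixed $\beta$, their joint spectrum is simple for all but finitely many $\alpha$, including all $\alpha$ transcendental over $\mathbb Q(\beta)$.
\item Let $\alpha$ be transcendental over $\mathbb Q(\beta)$. Fix a pants decomposition of $\Sigma$ and an ordering of the boundary circles of each pair of pants. The tensor products of unit joint eigenvectors form an orthonormal basis of $\cV_k(\Sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $\overline{z^\circ}=(z^\circ)^{-1}$. By Lemma~\ref{l.rho}, the adjoint of $\rho(D)$ is
$$p\,D^\dagger\big((z^\circ)^{-1}\big)\,p=\rho(D^\dagger).$$
By Lemma~\ref{l.D}, $\rho(\cD)$ is a commutative algebra closed under adjoints.

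(2) Substitute $x=\alpha\xi$. Then $D_j(\alpha\xi)$ is a polynomial in $\alpha$ and $\xi$, and we evaluate it at $\alpha=0$. Every $L_i'$ becomes $c_+$, so the leftward strand passes under all the sites. For $i>l$ the crossing $L_i$ becomes $c_+$, so the rightward strand passes over $V_\lambda$. For $i\le l$ it is $L_i(\xi\zeta^{-c_i(T)})$.

The resulting diagram is a circle around $V_\lambda$ which crosses the sites of $\mu$ as in $t_j(\xi)$. It differs from the diagram of Proposition~\ref{p.theta} only in that the sites end to the left of the axis, which amounts to conjugating by the braiding. By that proposition and Theorem~\ref{t.main}, at $\alpha=0$ the coefficients of the $D_j(\alpha\xi)$ in $\xi$ have a cyclic vector $v\in F$.

Choose monomials in these coefficients which, at $\alpha=0$, take $v$ to a basis of $F$. The determinant of the resulting vectors is a nonzero polynomial in $\alpha$. Since $\cC$ is defined over a number field, we may take its coefficients to be algebraic over $\mathbb Q(\beta)$. When $\alpha$ is not a root of this polynomial, the operators have a cyclic vector. Commuting normal operators with a cyclic vector have simple joint spectrum.

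(3) Apply (1) and (2) to each factor in the orthogonal decomposition used in the proof of Corollary~\ref{c.closed}.
\end{proof}

\end{document}
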